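\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathtt{T}}
\newcommand{\F}{\mathtt{F}}
\newcommand{\round}{\mathtt{round}}
\newcommand{\phip}[1]{\Phi^{(#1)}}
\newcommand{\xp}[1]{x^{(#1)}}
\newcommand{\yp}[1]{y^{(#1)}}
\newcommand{\Sgood}{S_{\mathrm{good}}}
\newcommand{\Sogp}{S_{\mathrm{ogp}}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{A Short Proof of the Algorithmic Phase Transition \\
of Random $k$-SAT for Low Degree Polynomials}
\author{Claude}
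\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a random $k$-SAT formula of clause density $\kappa 2^k\log k/k$, where $k$ is a large constant.
For $\kappa<1$, Coja-Oghlan's algorithm \texttt{Fix} finds a satisfying assignment in polynomial time.
Bresler and Huang showed that low degree polynomials fail to find one for $\kappa>\kappa^*\approx 4.911$, and conjectured that $\kappa^*$ can be replaced by $1$.

We give a short, self-contained proof of their theorem.
It works for every $\kappa>1$, so it also proves the conjecture.
The argument uses a new forbidden configuration, which is defined by Hamming distances and selected from a path of solutions by last exit times.
Ruling it out takes only the volume of a Hamming ball, union bounds, and a binomial tail estimate.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

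A random $k$-SAT formula on $n$ variables consists of $m$ clauses, each made of $k$ independent uniformly random literals.
For large $k$, solutions exist up to clause density $m/n=(1-o_k(1))2^k\log 2$ \cite{DSS22}, but known efficient algorithms stop much earlier.
The algorithm \texttt{Fix} \cite{Coj10} works up to density $(1-o_k(1))2^k\log k/k$.
To leading order, this is also where the solution space shatters \cite{AC08}.
Recent algorithms for connecting typical solutions \cite{WYYZ26} and for sampling them \cite{GSZ26} reach the same leading order.

The first barrier within a constant factor of this density that applies to a broad class of algorithms is due to Bresler and Huang \cite{BH21}.
They proved that low degree polynomials fail at density $\kappa 2^k\log k/k$ for all $\kappa>\kappa^*\approx4.911$, and that they succeed for $\kappa<1$.
Their hardness theorem excludes success probabilities very close to $1$.
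Huang and Sellke \cite{HS25} later combined the forbidden structure of \cite{BH21} with a better stability argument, and showed that polynomials of degree $o(n)$ succeed with probability $o(1)$.
These two papers are the closest to ours.

We reprove the theorem of Bresler and Huang with a different forbidden structure.
This structure is easier to analyze, and it loses no constant factor.
Table~\ref{tab:results} compares the results.

\begin{table}[h]
\centering
\def\arraystretch{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
Reference & Range of $\kappa$ & Degree $D$ & Bound on success probability \\
\hline\hline
\cite{BH21} & $\kappa>\kappa^*$ & $o(n/\log n)$ & $1-\exp(-O(D\log n))$ \\
\hline
\cite{HS25} & $\kappa>\kappa^*$ & $o(n)$ & $o(1)$ \\
\hline\hline
This work & $\kappa>1$ & $o(n)$ & $o(1)$ \\
\hline
\end{tabular}
\caption{Low degree hardness of random $k$-SAT at density $\kappa 2^k\log k/k$, for large $k$.}
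\label{tab:results}
\end{table}

\subsection{Earlier Work on the Overlap Gap Property}

Our proof belongs to the overlap gap property (OGP) program of Gamarnik and Sudan \cite{GS14}.
One shows that some configuration of solutions is unlikely to exist, and that a stable, successful algorithm would produce it.
Rahman and Vir\'ag \cite{RV17} introduced configurations of many solutions (multi-OGPs), and \cite{CGPR19} allowed the solutions to belong to an ensemble of correlated instances.
The method was applied to low degree polynomials in \cite{GJW20, Wei20}.

The main work in \cite{BH21} concerns the forbidden configuration.
It is defined through the empirical joint distribution of $k+1$ assignments and its conditional entropies.
Its analysis needs a continuity estimate for these entropies, a decoupling argument, and a truncated Chernoff bound that converts entropy into a lower bound on violated clauses.
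A second first moment computation handles independent instances.
Our proof needs none of these steps.
They are replaced by Definition~\ref{def:ruler} and the two lemmas of Section~\ref{sec:ogp}.

Several ingredients are borrowed.
Accumulating a small first moment gain over many solutions is the strategy of \cite{Wei20, BH21}.
Bounding coincidences between pairs of assignments through their Hamming distance appears in \cite{GS17}.
Our use of subcubes is analogous to Wein's comparison of an independent set with the union of its predecessors \cite{Wei20}.
Hierarchical forbidden structures appear in the branching OGP \cite{HS21}, and \cite[Section 10]{BH21} suggests trying them on $k$-SAT.
The stability argument of Section~\ref{sec:stability} follows \cite{HS25}, and we claim no novelty for it.
What is new is the configuration itself and its extraction from a single path by last exits.

\subsection{Notation}

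Logarithms are natural, and $[n]=\{1,\ldots,n\}$.
For strings $x,y$ of length $n$, $\Delta(x,y)$ is the fraction of positions where they differ, and $\Delta(x,Y)=\min_{y\in Y}\Delta(x,y)$.
For nonempty $Y\subseteq\{\T,\F\}^n$, $\mathrm{cube}(Y)$ is the smallest subcube containing $Y$.
Thus the coordinates on which all of $Y$ agrees are fixed, and the others are free.

\paragraph{Organization.}
Section~\ref{sec:results} states the results and Section~\ref{sec:sketch} motivates the construction.
Sections~\ref{sec:proof} through \ref{sec:stability} contain the whole proof of the main theorem.
Section~\ref{sec:local} treats local algorithms, and Section~\ref{sec:discussion} lists open questions.

\section{Results}
\label{sec:results}

We use the model and definitions of \cite{BH21}.
Let $\Phi_k(n,m)$ be the law of an ordered list of $m$ clauses of length $k$, whose $km$ literals are i.i.d.\ and uniform among the $2n$ possibilities.
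Throughout,
\[
    \alpha=\kappa 2^k\log k/k, \qquad m=\lfloor\alpha n\rfloor .
\]
An \emph{algorithm} is a measurable map $f(\Phi,\omega)\in\bR^n$, where the random seed $\omega$ is independent of $\Phi$.
Its output is read coordinatewise by the map $\round$, which sends $[1,\infty)$ to $\T$, $(-\infty,-1]$ to $\F$, and $(-1,1)$ to an error symbol.

\begin{definition}[Success]
An assignment $y\in\{\T,\F\}^n$ \emph{$\nu$-satisfies} $\Phi$ if it violates at most $\nu m$ clauses.
An algorithm $f$ \emph{$(\eta,\nu)$-succeeds} on $(\Phi,\omega)$ if some such $y$ has $\Delta(\round(f(\Phi,\omega)),y)\le\eta$.
\end{definition}

\subsection{Hardness for Low Degree Polynomials}

Encode a formula by the $2nkm$ indicators that a given position of a given clause holds a given literal.
An algorithm $f$ is a \emph{random degree-$D$ polynomial} if, for each $\omega$, every coordinate of $f(\cdot,\omega)$ is a polynomial of degree at most $D$ in these indicators.

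\begin{definition}[$(\delta,\gamma,\eta,\nu)$-solve]
An algorithm $f$ \emph{$(\delta,\gamma,\eta,\nu)$-solves} $\Phi_k(n,m)$ if, for $\Phi\sim\Phi_k(n,m)$, it $(\eta,\nu)$-succeeds with probability at least $1-\delta$ and $\E\norm{f(\Phi,\omega)}_2^2\le\gamma n$.
\end{definition}

\begin{theorem}[Hardness for low degree polynomials]
\label{thm:main}
For every $\kappa>1$ there are $c,k^*>0$ such that for every $k\ge k^*$ there is $n^*$ with the following property.
Let $n\ge n^*$, $\eta=c/k$, and $\gamma,D\ge1$.
\begin{enumerate}[label=(\alph*)]
\item Suppose $\gamma D\le n$, $\nu\le c2^{-k}$ and $\delta\in[0,1]$.
If a random degree-$D$ polynomial $(\delta,\gamma,\eta,\nu)$-solves $\Phi_k(n,m)$, then
\[
    (1-\delta)^2\le\Big(1+\frac{k^2}{c}\Big)\,\frac{\gamma D}{n}\log\frac{en}{\gamma D}.
\]
\item Suppose $\nu=\frac{1}{k^22^k}$, $D\le\frac{n}{\gamma\log n}$ and $\delta\le\exp(-\gamma D\log n)$.
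Then no random degree-$D$ polynomial $(\delta,\gamma,\eta,\nu)$-solves $\Phi_k(n,m)$.
\end{enumerate}
\end{theorem}

Part (b) is the main theorem of Bresler and Huang \cite[Theorem 2.6]{BH21}, with their constants $C_1,C_2$ both equal to $1$ and with $\kappa>1$ in place of $\kappa>\kappa^*$.
The constant $1$ cannot be lowered.
For $\kappa<1$, large $k$ and any $\eta>k^{-12}$, a constant degree polynomial $(o(1),O(1),\eta,0)$-solves $\Phi_k(n,m)$ \cite[Theorem 2.14]{BH21}.
Our proofs use neither this fact nor any other result of \cite{BH21}.

\subsection{Hardness for Local Algorithms}

The \emph{factor graph} of $\Phi$ joins each clause to its $k$ variables by signed edges.
An \emph{$R$-local algorithm} puts i.i.d.\ labels on the vertices and edges.
It then gives each variable a value $\pm1$, determined by the signed and labeled radius-$R$ neighborhood of that variable.

\begin{theorem}[Hardness for local algorithms]
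\label{thm:local}
Let $\kappa>1$, and let $c,k^*$ be as in Theorem~\ref{thm:main}.
For fixed $k\ge k^*$ and $R$, every $R$-local algorithm $(c/k,c2^{-k})$-succeeds with probability at most $\exp(-\Omega(n))$.
The implied constant depends only on $\kappa,k,R$.
\end{theorem}

Together, Theorems~\ref{thm:main} and \ref{thm:local} prove \cite[Conjecture 2.7]{BH21}.

\subsection{Hardness for Stable Algorithms}

Both theorems follow from one inequality, which holds for all algorithms.
To \emph{$\eps$-resample} a formula is to replace each clause, independently with probability $\eps$, by a fresh random clause.

\begin{theorem}[Success forces instability]
\label{thm:stable}
For every $\kappa>1$ there are $c,k^*>0$ such that the following holds for $k\ge k^*$, $n\ge k^2$, $\eta=c/k$, $\nu=c2^{-k}$ and $0<\eps\le c$.
Let $\Phi\sim\Phi_k(n,m)$, and let $\Phi'$ be an $\eps$-resampling of $\Phi$.
For an algorithm $f$, set
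\[
    p=\P\big[\text{$f$ $(\eta,\nu)$-succeeds on $(\Phi,\omega)$}\big],
    \qquad
    u=\P\big[\norm{f(\Phi,\omega)-f(\Phi',\omega)}_2^2>4\eta n\big].
\]
Then $p^2\le u+2\exp(-\eps n/(2k))$.
\end{theorem}

\section{Sketch of Main Ideas}
\label{sec:sketch}

This section is informal, and the proofs do not depend on it.

Build a list of solutions one at a time, and track the logarithm of the expected number of such lists in units of $n\log k/k$.
Choosing the next assignment at distance $r/k$ from an earlier one adds about $r$ units of entropy.
Suppose its restriction to $k$ random variables differs from all earlier restrictions with probability $s$.
Then requiring it to be a solution subtracts about $\kappa s$ units, which we call its energy.
With just one predecessor, $s\approx1-e^{-r}$, and energy exceeds entropy for small $r$ exactly when $\kappa>1$.

The difficulty is that the first assignment has $2^n$ choices.
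We use $k$ further assignments to pay for it, and each of them must be compared with all of its predecessors.
A union bound calls for $r\approx\log k$.
This is the source of the extra factor $\log k$ in \cite{GS17}, which the entropy analysis of \cite{BH21} reduces to $\kappa^*$.
We keep the union bound and change the way the assignments are selected.

\paragraph{Last exits.}
A stable algorithm, run on a slowly changing formula, traces a path of solutions.
We select the next solution when the path leaves the $(r/k)$-neighborhood of the earlier ones \emph{for the last time}.
This costs $r$ units once, and it separates all earlier selections from \emph{all} later ones.
Long steps can therefore be rare.
We space them like the marks on a ruler: for a large constant $b$, every $b^v$th step has $r\ge3v\log b$.
The long steps cost only $O(\log b/b)$ units per assignment on average.
Yet for each assignment, the union bound over all earlier blocks of $b$ assignments sums to $O(1/b)$.

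\paragraph{Subcubes.}
Inside a block we take short steps, with $r=\lambda$ small, and measure distance from the subcube spanned by the block so far.
This subcube has dimension at most $bn/k$, so it contributes only $b/\log k$ units of entropy.
The new assignment has $\lambda n/k$ coordinates where it differs from all its predecessors in the block at once.
So the block behaves like a single predecessor, and we recover $s\approx1-e^{-\lambda}$.

\paragraph{Time as distance.}
Two assignments are also unlikely to violate the clause in a given position if the formula has been resampled a great deal between them.
We therefore add elapsed time to Hamming distance.
The path then leaves every neighborhood automatically, and independent instances need no separate treatment.

\section{Proof of Impossibility for Stable Algorithms}
\label{sec:proof}

Fix $\kappa>1$, and choose $\lambda\in(0,\frac12]$ with $\kappa(1-e^{-\lambda})>\lambda$.
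Then choose an integer $b\ge4$ so large that
\[
    h=\lambda+\frac{1+3\log b}{b-1}
    \qquad\text{and}\qquad
    g=1-e^{-\lambda}-\frac5b
\]
satisfy $h\le1$ and $\kappa g>h$.
Set $c=b^{-2}$.
Finally, choose $k^*\ge b$ such that all $k\ge k^*$ satisfy
\begin{equation}
\label{eq:large-k}
    k2^{-k}\le1/b
    \qquad\text{and}\qquad
    (\kappa g-h)\log k\ge b+4.
\end{equation}
These $c,k^*$ serve in all three theorems.
Let $k,n,\eta,\nu,\eps,f,p,u$ be as in Theorem~\ref{thm:stable}.

\subsection{The Interpolation Path}

Let $T$ be the power of $2$ with $k/\eps\le T<2k/\eps$.
Sample $\phip0\sim\Phi_k(n,m)$, and for $t\in[T]$ let $\phip t$ be an $\eps$-resampling of $\phip{t-1}$.
We run $f$ on all these formulas with one independent seed $\omega$.
Call step $t\in[T]$ \emph{good} if $f$ $(\eta,\nu)$-succeeds on both $(\phip{t-1},\omega)$ and $(\phip t,\omega)$, and
\[
    \big\|f(\phip{t-1},\omega)-f(\phip t,\omega)\big\|_2^2\le4\eta n .
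\]

\subsection{Rulers}

Divide the indices $0,\ldots,k$ into \emph{blocks} $\{0,\ldots,b-1\}$, $\{b,\ldots,2b-1\}$, and so on; the last block may be shorter.
For $\ell\in[k]$, let $v(\ell)$ be the largest $v$ such that $b^v$ divides $\ell$, and put
\[
    r_\ell=\lambda+3v(\ell)\log b .
\]
Since $\sum_{\ell=1}^k v(\ell)=\sum_{v\ge1}\lfloor k/b^v\rfloor\le k/(b-1)$, we have
\begin{equation}
\label{eq:length}
    \sum_{\ell=1}^k(r_\ell+1/b)\le hk .
\end{equation}
Given times $t_0,\ldots,t_{\ell-1}$ and assignments $\yp0,\ldots,\yp{\ell-1}$, define
\[
    Y_\ell=
    \begin{cases}
        \{\yp0,\ldots,\yp{\ell-1}\} & \text{if $b\mid\ell$},\\
        \mathrm{cube}\big(\{\yp j:\text{$j<\ell$ lies in the block of $\ell$}\}\big) & \text{otherwise},
    \end{cases}
\]
and
\[
    d_\ell(t,y)=\eps(t-t_{\ell-1})+k\Delta(y,Y_\ell).
\]
In both cases $\yp{\ell-1}\in Y_\ell$, so $d_\ell(t_{\ell-1},\yp{\ell-1})=0$.

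\begin{definition}[Ruler]
\label{def:ruler}
A \emph{ruler} consists of integers $0=t_0<t_1<\cdots<t_k$ and assignments $\yp0,\ldots,\yp k\in\{\T,\F\}^n$ such that for every $\ell\in[k]$,
\begin{itemize}[leftmargin=60pt]
\item[(NEAR)] $d_\ell(t_\ell,\yp\ell)\le r_\ell+1/b$;
\item[(FAR)] $d_\ell(t_j,\yp j)\ge r_\ell$ for all $j$ with $\ell\le j\le k$.
\end{itemize}
\end{definition}

Summing (NEAR) over $\ell$ and using \eqref{eq:length} gives $\eps t_k\le hk\le k$.
So every ruler has $t_k\le T$.
The set of rulers is deterministic.
We say that a ruler is \emph{satisfying} if $\yp\ell$ $\nu$-satisfies $\phip{t_\ell}$ for all $\ell$.

\subsection{Outline of the Proof}

Let $\Sgood$ be the event that all $T$ steps are good, and let $\Sogp$ be the event that no ruler is satisfying.

\begin{proposition}
\label{prop:disjoint}
The events $\Sgood$ and $\Sogp$ are disjoint.
\end{proposition}

\begin{proposition}
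\label{prop:ogp}
We have $\P(\Sogp^c)\le2^Te^{-n}$.
\end{proposition}

\begin{proposition}
\label{prop:good}
If $p^2\ge u$, then $\P(\Sgood)\ge(p^2-u)^T$.
\end{proposition}

These are proved in Subsection~\ref{subsec:construct}, Section~\ref{sec:ogp} and Subsection~\ref{subsec:good}, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We may assume $p^2\ge u$.
The three propositions give $(p^2-u)^T\le2^Te^{-n}$.
Hence $p^2-u\le2e^{-n/T}\le2\exp(-\eps n/(2k))$.
\end{proof}

\subsection{Constructing a Ruler from Algorithm Outputs}
\label{subsec:construct}

\begin{proof}[Proof of Proposition~\ref{prop:disjoint}]
Assume $\Sgood$.
For $0\le t\le T$, choose an assignment $\xp t$ that $\nu$-satisfies $\phip t$ and is within distance $\eta$ of $\round(f(\phip t,\omega))$.
Suppose $\xp{t-1}_i\ne\xp t_i$.
Then either one of these two bits differs from the corresponding rounded output, or $|f_i(\phip{t-1},\omega)-f_i(\phip t,\omega)|\ge2$.
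The first case covers at most $2\eta n$ coordinates $i$, and the second at most $\eta n$.
Thus $\Delta(\xp{t-1},\xp t)\le3\eta$.
Extend the sequence by setting $\xp t=\xp T$ for $t>T$.

Put $t_0=0$ and $\yp0=\xp0$, and suppose the terms with index below $\ell$ have been chosen.
On the integers $t\ge t_{\ell-1}$, the function $t\mapsto d_\ell(t,\xp t)$ starts at $0$ and tends to infinity.
In one step it increases by at most $\eps+3k\eta\le4c\le1/b$.
Let $t_\ell-1$ be the \emph{last} time at which it is less than $r_\ell$, and put $\yp\ell=\xp{t_\ell}$.
The function is at most $r_\ell+1/b$ at time $t_\ell$, which is (NEAR).
It is at least $r_\ell$ at all times $t\ge t_\ell$, which gives (FAR).

We have built a ruler.
In particular $t_k\le T$, so this ruler is satisfying and $\Sogp$ fails.
\end{proof}

\section{Proof of the Ensemble Multi-OGP}
\label{sec:ogp}

Proposition~\ref{prop:ogp} is a first moment bound, with the following two factors.

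\begin{lemma}[Entropy]
\label{lem:entropy}
There are at most $2^T\exp\big(n(h\log k+b+2)\big)$ rulers.
\end{lemma}

\begin{lemma}[Energy]
\label{lem:energy}
Each ruler is satisfying with probability at most $\exp(1-\kappa gn\log k)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:ogp}]
By \eqref{eq:large-k}, the product of the two bounds is at most $2^Te^{1-2n}\le2^Te^{-n}$.
\end{proof}

\subsection{Upper Bounding the Entropy}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
We first check that $|Y_\ell|\le2^{bn/k}$ in every ruler.
If $b\mid\ell$, this holds because $|Y_\ell|\le k$ and $n\ge k^2$.
Otherwise $Y_\ell$ is a subcube, grown from the first assignment of its block by adjoining fewer than $b$ assignments $\yp j$ with $b\nmid j$.
Adjoining $\yp j$ frees exactly $n\Delta(\yp j,Y_j)$ coordinates.
By (NEAR), this number is at most $(\lambda+1/b)n/k\le n/k$.
So $Y_\ell$ has dimension at most $bn/k$.

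For any $\rho\ge0$, the number of assignments that differ from a given one in at most $\rho$ coordinates is
\[
    \sum_{i\le\rho}\binom ni\le k^\rho\sum_{i=0}^n\binom ni k^{-i}\le k^\rho e^{n/k}.
\]
There are at most $2^T$ choices for $\{t_1,\ldots,t_k\}\subseteq[T]$, and $2^n$ choices for $\yp0$.
Given the earlier assignments, (NEAR) leaves at most $2^{bn/k}\,k^{(r_\ell+1/b)n/k}\,e^{n/k}$ choices for $\yp\ell$.
By \eqref{eq:length}, the number of rulers is at most $2^T\,2^{(b+1)n}\,k^{hn}\,e^n$, which is within the stated bound.
\end{proof}

\subsection{Lower Bounding the Energy}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Fix a ruler and a clause index $a\in[m]$.
Let $V_\ell$ be the event that $\yp\ell$ violates the $a$th clause of $\phip{t_\ell}$.
We will show that
\begin{equation}
\label{eq:one-clause}
    q:=\P(V_1\cup\cdots\cup V_k)\ge k2^{-k}(g+2/b).
\end{equation}

Fix $\ell\in[k]$, and let $I\in[n]^k$ list the variables in the $a$th clause of $\phip{t_\ell}$.
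The tuple $I$ is uniform and independent of the times at which clause $a$ is resampled.
For $0\le j<\ell$, let
\[
    W_j=\big\{\text{clause $a$ is not resampled at any time in $(t_j,t_\ell]$, and $\yp j,\yp\ell$ agree on $I$}\big\}.
\]
Given $I$ and the resampling times, the $k$ signs of the clause are uniform.
Hence $V_\ell$ has probability $2^{-k}$ and is independent of $(W_j)_{j<\ell}$.
If clause $a$ is not resampled in $(t_j,t_\ell]$, then $V_j\cap V_\ell$ implies $W_j$, because two assignments that violate the same clause agree on its variables.
Given that it is resampled, the clauses at times $t_j$ and $t_\ell$ are independent, and $V_j\cap V_\ell$ has probability $4^{-k}$.
Therefore
\begin{equation}
\label{eq:new-violation}
    \P\Big(V_\ell\setminus\bigcup_{j<\ell}V_j\Big)
    \ge2^{-k}\Big(1-\P\Big(\bigcup_{j<\ell}W_j\Big)-k2^{-k}\Big).
\end{equation}
We split the union of the $W_j$ into two parts.

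\emph{Indices $j$ in the block of $\ell$.}
These exist only if $b\nmid\ell$, in which case $Y_\ell$ is a subcube containing each such $\yp j$.
There are $n\Delta(\yp\ell,Y_\ell)$ coordinates at which $\yp\ell$ differs from every point of this subcube.
If any of these $W_j$ occurs, then $I$ avoids all those coordinates, and clause $a$ is not resampled in $(t_{\ell-1},t_\ell]$.
By (FAR), this has probability
\[
    (1-\eps)^{t_\ell-t_{\ell-1}}\big(1-\Delta(\yp\ell,Y_\ell)\big)^k
    \le\exp\big(-d_\ell(t_\ell,\yp\ell)\big)\le e^{-\lambda}.
\]

\emph{Indices $j$ in earlier blocks.}
Choose an integer $i\in(j,\ell]$ maximizing $v(i)$, and let $v=v(i)$.
The interval contains a multiple of $b$, so $v\ge1$.
Thus $\yp j\in Y_i$, and also $t_j\le t_{i-1}$.
By (FAR) at the index $i$,
\[
    \P(W_j)=(1-\eps)^{t_\ell-t_j}\big(1-\Delta(\yp\ell,\yp j)\big)^k
    \le\exp\big(-d_i(t_\ell,\yp\ell)\big)\le e^{-r_i}\le b^{-3v}.
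\]
The interval $(j,\ell]$ contains no multiple of $b^{v+1}$, so $\ell-j<b^{v+1}$.
Each value of $v$ therefore arises from fewer than $b^{v+1}$ indices $j$.
The earlier blocks contribute at most
\[
    \sum_{v\ge1}b^{v+1}b^{-3v}=\frac{b}{b^2-1}\le\frac2b .
\]

Since $k2^{-k}\le1/b$, the right side of \eqref{eq:new-violation} is at least $2^{-k}(1-e^{-\lambda}-3/b)=2^{-k}(g+2/b)$.
The events on the left side are disjoint for different $\ell$, so summing proves \eqref{eq:one-clause}.

Let $X$ count the indices $a\in[m]$ for which $V_1\cup\cdots\cup V_k$ occurs.
Different clauses evolve independently, so $X\sim\mathrm{Bin}(m,q)$.
If the ruler is satisfying, then $X\le k\nu m=k2^{-k}m/b^2$.
Markov's inequality applied to $b^{-X}$ gives
\begin{align*}
    \P(X\le k\nu m)
    &\le b^{k\nu m}\big(1-(1-1/b)q\big)^m \\
    &\le\exp\Big(k2^{-k}m\Big[\frac{\log b}{b^2}-\Big(1-\frac1b\Big)\Big(g+\frac2b\Big)\Big]\Big)
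    \le\exp(-gk2^{-k}m).
\end{align*}
The last step uses $\log b\le b$ and $g+2/b\le1$.
The lemma follows because $k2^{-k}m\ge\kappa n\log k-1$ and $0<g<1$.
\end{proof}

\section{Stability Along the Path}
\label{sec:stability}

\subsection{The Probability that All Steps are Good}
\label{subsec:good}

Using reversibility to treat success and stability together is an idea of Huang and Sellke \cite{HS25}.
The inequality $P_T\ge P_1^T$ below is also a case of the Blakley--Roy inequality \cite{BR65}.

\begin{proof}[Proof of Proposition~\ref{prop:good}]
Let $P_s$ be the probability that steps $1,\ldots,s$ are good.
Condition on $\omega$, on the set of clause indices resampled in step $1$, and on the clauses at all other indices.
Then $\phip0$ and $\phip1$ are i.i.d.
By Jensen's inequality, $f$ succeeds on both with probability at least $p^2$.
Hence $P_1\ge p^2-u$.

The same conditioning shows that $(\phip0,\phip1)$ is exchangeable, so the Markov chain $(\phip t)$ is stationary and reversible.
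Thus for $2s\le T$, the paths $(\phip s,\ldots,\phip0)$ and $(\phip s,\ldots,\phip{2s})$ are i.i.d.\ given $(\phip s,\omega)$.
Goodness of a step is symmetric in its two formulas, so
\[
    P_{2s}=\E\Big[\P\big(\text{steps $1,\ldots,s$ are good}\mid\phip s,\omega\big)^2\Big]\ge P_s^2 .
\]
As $T$ is a power of $2$, we conclude that $P_T\ge P_1^T\ge(p^2-u)^T$.
\end{proof}

This completes the proof of Theorem~\ref{thm:stable}.

\subsection{Completing the Proof for Low Degree Polynomials}

It remains to apply the standard noise stability bound for polynomials; compare \cite[Chapter 8]{OD14} and \cite{GJW20}.

\begin{lemma}
\label{lem:noise}
Let $f$ be a random degree-$D$ polynomial, let $\Phi\sim\Phi_k(n,m)$, and let $\Phi'$ be an $\eps$-resampling of $\Phi$.
Then $\E\norm{f(\Phi,\omega)-f(\Phi',\omega)}_2^2\le2\eps D\,\E\norm{f(\Phi,\omega)}_2^2$.
\end{lemma}

\begin{proof}
It suffices to treat a fixed $\omega$.
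Take an orthonormal basis, containing the constant $1$, for the functions of one random clause.
Products $\chi$ of one basis element per clause form an orthonormal basis for the functions of $\Phi$.
If $\chi$ has $|\chi|$ nonconstant factors, then $\E[\chi(\Phi')\mid\Phi]=(1-\eps)^{|\chi|}\chi(\Phi)$.
Each monomial of $f$ depends on at most $D$ clauses, so $f=\sum_{|\chi|\le D}\hat f_\chi\,\chi$ for some vectors $\hat f_\chi\in\bR^n$.
Hence
\[
    \E\norm{f(\Phi)-f(\Phi')}_2^2
    =2\sum_{|\chi|\le D}\big(1-(1-\eps)^{|\chi|}\big)\|\hat f_\chi\|_2^2
    \le2\eps D\,\E\norm{f(\Phi)}_2^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), we may take $\nu=c2^{-k}$, since raising $\nu$ only makes success easier.
Let $z=\gamma D/n\in[1/n,1]$ and $\eps=\frac{2k}{n}\log\frac ez$.
Take $n^*\ge k^2$ so large that $\frac{2k}{n}\log(en)\le c$ for all $n\ge n^*$.
Then $0<\eps\le c$.
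By Lemma~\ref{lem:noise} and Markov's inequality,
\[
    u\le\frac{2\eps D\gamma n}{4\eta n}=\frac{k^2}{c}\,z\log\frac ez .
\]
Also $2\exp(-\eps n/(2k))=2z/e\le z\log\frac ez$.
Since $p\ge1-\delta$, Theorem~\ref{thm:stable} gives (a).

For (b), note that $\frac1{k^22^k}\le c2^{-k}$ because $k\ge b$.
The hypotheses give $\delta\le1/n$ and $z\le1/\log n$.
The function $z\log\frac ez$ is increasing on $(0,1]$, so (a) would imply
\[
    \Big(1-\frac1n\Big)^2\le\Big(1+\frac{k^2}{c}\Big)\frac{1+\log\log n}{\log n}.
\]
This is false for all $n\ge n^*$ once $n^*=n^*(\kappa,k)$ is large enough.
\end{proof}

\section{Proof of Impossibility for Local Algorithms}
\label{sec:local}

This section is not needed for Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We claim that for each $\theta\in(0,1)$ there is $\theta'\in(0,\theta)$, independent of $n$, with the following property.
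With probability at least $1-e^{-n}$, every set of at most $\theta'n$ vertices of the factor graph has at most $\theta n$ vertices within distance $1$.
Indeed, take a union bound over sets of variables and sets of literal positions.
The probability that some set of at most $\theta'n$ variables occupies at least $\theta n/2$ positions is at most $2^n2^{km}(\theta')^{\theta n/2}$, which is at most $e^{-n}$ for small $\theta'$.
Otherwise the neighborhood in question has at most $(k+1)\theta'n+\theta n/2$ vertices, which is at most $\theta n$ for small $\theta'$.

Apply the claim $R$ times, starting from $\theta=\eta/2$.
We obtain $\theta_0>0$ such that, with probability at least $1-Re^{-n}$, every set of at most $\theta_0n$ vertices has at most $\eta n/2$ vertices within distance $R$.

Index the edges of the factor graph by $[m]\times[k]$, so that the labels of an $R$-local algorithm $f$ form a seed $\omega$ independent of the formula.
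Take $\eps=\min(c,\theta_0/(2\alpha))$.
By Hoeffding's inequality, with probability $1-e^{-\Omega(n)}$ at most $\theta_0n$ clauses are resampled in passing from $\Phi$ to $\Phi'$.
The output at a variable can change only if that variable is within distance $R$ of a resampled clause in one of the two factor graphs.
So with probability $1-e^{-\Omega(n)}$, at most $\eta n$ outputs change, each by $2$.
Thus $u\le e^{-\Omega(n)}$, and Theorem~\ref{thm:stable} gives $p\le e^{-\Omega(n)}$.
\end{proof}

\section{Discussion}
\label{sec:discussion}

Combined with the achievability result of \cite{BH21}, our theorems place the threshold for low degree polynomials and local algorithms at $(1+o_k(1))2^k\log k/k$.
We close with two questions.

\paragraph{Lower order terms.}
The reconstruction threshold is $\frac{2^k}{k}(\log k+\log\log k+O_k(1))$ \cite{WYYZ26}, and solutions can be sampled efficiently below it \cite{GSZ26}.
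We fix $\kappa>1$ before taking $k$ large, so our results say nothing at this precision.
Do stable algorithms stop at reconstruction?

\paragraph{Other random CSPs.}
The construction of a ruler uses nothing about $k$-SAT.
The form of the constraints enters the proof of Theorem~\ref{thm:stable} only through Lemma~\ref{lem:energy}.
It would be interesting to know whether last exits give sharp thresholds for other problems, such as coloring sparse random graphs.

\end{document}
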